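\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\HH{\mathrm{HH}}
\def\KS{\mathrm{KS}}
\def\ch{\mathrm{ch}}
\def\td{\mathrm{td}}
\def\tr{\mathrm{tr}}
\def\id{\mathrm{id}}
\def\Supp{\mathrm{Supp}\,}

\begin{document}

\title{Stability conditions, point-like objects and Fourier--Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mukai's theorem on two-dimensional moduli spaces of sheaves on a
K3 surface to Calabi--Yau threefolds: every projective three-dimensional
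moduli space of stable point-like objects is a twisted Fourier--Mukai
partner. No fibration, birational map or orthogonality between different
objects is assumed. The theorem is the case of equality in an inequality
for the virtual canonical bundle, which needs only one point-like object.

In every dimension, we show that a complete moduli space of point-like
objects behaves like an \'etale covering and has a degree. We prove that it
is a twisted partner in dimension four, apart from two kinds of exceptions,
and in all dimensions under a condition on its Betti numbers.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction: Mukai's theorem}

\subsection{K3 surfaces}
Let $X$ be a projective K3 surface, and $M$ a projective two-dimensional
moduli space of stable sheaves $P_y$ on $X$. By the work of S.~Mukai
\cite{Muk87}, completed in \cite{Bri99} and \cite{Cal00}, the universal
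sheaf induces an equivalence $D(M,\alpha)\cong D(X)$ of bounded derived
categories. Here $\alpha$ is the Brauer class obstructing an untwisted
universal sheaf. We say that $M$ is a \emph{twisted Fourier--Mukai partner}
of $X$.

The essential point is the orthogonality relation
\begin{equation}\label{orth}
\Ext^*(P_y,P_z)=0\qquad\text{for } y\neq z.
\end{equation}
Stability and Serre duality kill $\Hom$ and $\Ext^2$, and then
Riemann--Roch kills $\Ext^1$. On a Calabi--Yau threefold the same reasoning
leaves $\Ext^1$ and $\Ext^2$, and only says that their dimensions agree.

\subsection{Point-like objects}
From now on, $X$ is a smooth connected complex projective variety of
dimension $n\ge3$ with $\omega_X\cong\OO_X$.

\begin{Def}
An object $P\in D(X)$ is \emph{point-like} if $\Ext^*(P,P)$ is an exterior
algebra on $n$ generators of degree one.
\end{Def}

The reconstruction theorem of Bondal and Orlov \cite{BO01} fails for such
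$X$. Bayer and Manin \cite[section 0.6]{BaM} proposed to replace it by a
description of all varieties with a given derived category as moduli
spaces of stable point-like complexes.

Such a description has two directions. If $Y$ is a partner of $X$, one can
transport to $D(X)$ any stability condition on $Y$ for which the sheaves
$\OO_y$ are stable. This exhibits $Y$ as a moduli space of the required
kind; for the existence of stability conditions see \cite{Li26}. This paper
is about the other direction:

\smallskip
\emph{Is every complete moduli space of stable point-like objects a twisted
partner of $X$?}
\smallskip

In other words, we ask whether (\ref{orth}) follows from conditions on one
object at a time.

\subsection{Results}
Stability may be taken in the sense of Gieseker or of Bridgeland. We use
only the two consequences listed in definition \ref{def:family}. We write
$P$ for the twisted universal object and $\Phi\colon D(M,\alpha)\to D(X)$
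for the functor it defines.

\begin{Thm}\label{thm:three}
Let $n=3$ and $H^1(X,\OO_X)=0$. Let $M$ be a projective three-dimensional
irreducible component of a moduli space of stable objects, with its reduced
structure. Assume that at least one object of $M$ is point-like, and let
$\kappa=\det\RHom(P,P)$ be the virtual canonical bundle. Then
$$\kappa\cdot H^2\ge0$$
for every ample divisor $H$ on $M$. Equality holds if and only if $M$ is
smooth and $\Phi$ is an equivalence.

In particular, if all objects of $M$ are point-like, then $M$ is a twisted
Fourier--Mukai partner of $X$.
\end{Thm}

Without the assumption on $H^1(X,\OO_X)$, and in dimension four, the answer
to our question can be negative. The next theorem describes the general
situation. We write $e$ for the topological Euler characteristic.

\begin{Thm}\label{thm:general}
Let $M$ be a projective $n$-dimensional component of a moduli space of
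stable objects, all of which are point-like.
\begin{enumerate}
\item $M$ is smooth and $\omega_M\cong\OO_M$. The category $D(X)$ is the
category of modules over a separable monad on $D(M,\alpha)$. There is a
positive integer $d$, the \emph{index} of $M$, such that $e(M)=d\,e(X)$.
\item If $h^{p,0}(M)=0$ for $0<p<n$, then $d=1$, and (\ref{orth}) holds
for all $z\neq y$ whenever $y$ lies outside a proper closed subset of $M$.
\item $\Phi$ is an equivalence in each of the following cases:
\begin{enumerate}
\item $b_i(M)=b_i(\P^n)$ for all $i\le n-2$;
\item $n=4$, $b_1(M)=0$, and $M$ is not a product of two K3 surfaces.
\end{enumerate}
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:four}
Let $n=4$, and assume that $e(X)$ is neither zero nor a positive divisor of
$576$. Then every $M$ as in theorem \ref{thm:general} is a twisted
Fourier--Mukai partner of $X$.
\end{Cor}

This covers both known deformation types of hyperk\"ahler fourfolds, where
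$e(X)=324$ or $108$. In dimensions three and four, being point-like can be
read off from a holomorphic form on $M$, the analog of Mukai's symplectic
form: see lemma \ref{lem:form}.

For $n\ge5$ our answer is only partial. We do not know whether the closed
subset in (2) can always be taken to be empty. Nor do we address the last
step of the program in \cite{BaM}, which asks for a description of the
wall-crossing.

\subsection{Earlier work}
Threefold analogs of Mukai's duality were discussed by Donaldson and Thomas
\cite{DT98, Tho00}. The closest general results known to us are those of
Bridgeland--Maciocia \cite{BrM02} and Bridgeland--King--Reid \cite{BKR01}.
Their method proves (\ref{orth}), and the smoothness of $M$, once the locus
in $M\times M$ where (\ref{orth}) fails is known to have dimension at most
$n+1$. In their applications this bound comes from a fibration or a
contraction. We take from them the use of the intersection theorem and the
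argument for smoothness. Our contribution is to obtain orthogonality
without an auxiliary morphism, from Hodge theory and the position of this
locus relative to the diagonal.

Intersections of subvarieties with the diagonal were studied for other
purposes by Lehmann and Ottem \cite{LO18}. The view of a separable algebra
of kernels as a generalized orbifold is that of Carqueville and Runkel
\cite{CR16}.

\subsection{Plan of this paper}
Section \ref{sect:families} sets up families of stable objects and studies
them near the diagonal. Theorem \ref{thm:three} is proved in section
\ref{sect:three}. Section \ref{sect:index} constructs the index. In section
\ref{sect:diagonal} we study subvarieties that avoid the diagonal, and
finish the proof of theorem \ref{thm:general}. Section \ref{sect:examples}
contains the counterexamples.

\section{Families of stable objects}\label{sect:families}

\subsection{The moduli problem}
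All functors are derived.

\begin{Def}\label{def:family}
A \emph{stable family} consists of an integral projective variety $M$ of
dimension $n$, the class $\alpha$ of an Azumaya algebra on $M$, and an
$\alpha^{-1}$-twisted perfect complex $P$ on $M\times X$, such that:
\begin{enumerate}
\item[(S1)] $\Ext^i(P_y,P_z)=0$ for $i\le0$, except that
$\Hom(P_y,P_y)=\C$;
\item[(S2)] the Kodaira--Spencer map
$\KS\colon T_yM\to\Ext^1(P_y,P_y)$ is injective for all $y$.
\end{enumerate}
The family is \emph{point-like} if every $P_y$ is point-like.
\end{Def}

The components in theorems \ref{thm:three} and \ref{thm:general} carry
stable families, and we will prove both theorems for arbitrary stable
families. By (S1) and Serre duality,
\begin{equation}\label{range}
\Ext^i(P_y,P_z)=0\qquad\text{if } y\ne z \text{ and } i\notin[1,n-1].
\end{equation}

\subsection{Two standard tools}

\begin{Prop}\label{prop:intersection}
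Let $A$ be a noetherian local $\C$-algebra of dimension $c$. Let $F$ be a
non-exact complex of finite free $A$-modules in degrees $[-l,0]$, with
cohomology of finite length.
\begin{enumerate}
\item We have $c\le l$.
\item If $c=l$ and $A$ is regular, then $H^i(F)=0$ for $i\ne0$.
\item If $c=l$ and $H^0(F)$ is the residue field, then $A$ is regular.
\end{enumerate}
\end{Prop}

The first two claims are the new intersection theorem and the acyclicity
lemma, see \cite{Rob98}. The third is proved in \cite{BI06}.

\begin{Prop}[\cite{BO95, Bri99}, {\cite[section 3.2]{Cal00}}]
\label{prop:criterion}
If $M$ is smooth and the stable family satisfies (\ref{orth}), then $\Phi$
is an equivalence.
\end{Prop}

\subsection{The Ext complex near the diagonal}
Let $P_1,P_2$ be the two pull-backs of $P$ to $M\times M\times X$, and let
$K$ be the push-forward of $P_1^\vee\otimes P_2$ to $M\times M$. This is a
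twisted perfect complex with fiber $\RHom(P_y,P_z)$ at $(y,z)$.

Fix $y\in M$, put $A=\widehat\OO_{M,y}$, and trivialize $\alpha$ over $A$.
Let $Q$ be the dual of the restriction of $K$ to
$\{y\}\times\mathrm{Spec}\,A$. For an $A$-module $G$ of finite length, base
change and the projection formula give
$$\RHom_A(Q,G)=\RHom_X(P_y,\Phi(G)).$$
Let $u\colon Q\to\C$ correspond to the identity of $P_y$.

\begin{Lem}\label{lem:local}
\begin{enumerate}
\item $Q$ is represented by a complex of finite free modules in degrees
$[-n,0]$, and $H^0(Q)=\C$.
\item If $P_y$ is point-like, then $M$ is smooth at $y$, and $\Phi$ induces
an isomorphism $\Ext^*(\OO_y,\OO_y)\cong\Ext^*(P_y,P_y)$. Moreover,
$\Ext^*(P_y,P_z)=0$ for all $z\neq y$ near $y$.
\end{enumerate}
\end{Lem}

The first part follows \cite{BKR01}. The ranks of a minimal complex for $Q$
are the dimensions of the spaces $\Ext^i(P_y,P_y)$. This gives the range of
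degrees, and shows that $H^0(Q)=A/I$ for a proper ideal $I$. If $I$ is not
maximal, choose an ideal $J\supset I$ of colength two. It defines a tangent
vector $t\ne0$. The morphism $Q\to A/J$ lifts $u$, so the triangle
$P_y\to\Phi(A/J)\to P_y$ splits. Its class is $\KS(t)$, contrary to (S2).

If $P_y$ is point-like, then $\dim T_yM\le n$ by (S2). Hence $M$ is smoothat $y$ and $\KS$ is bijective. The map induced by $\Phi$ is a homomorphism
of exterior algebras which is bijective on generators, so it is an
isomorphism. This map is $\RHom_A(u,\C)$. Therefore $u$ is a
quasi-isomorphism, and $y$ is an isolated point of the support of
$K|_{\{y\}\times M}$. \qed

\subsection{The holomorphic form}\label{subsect:form}
Assume that $M$ is smooth. Choose an $\alpha$-twisted vector bundle
$W\neq0$. For an $\alpha$-twisted complex $G$, put
$$\ch(G)=\ch(G\otimes W^\vee)\big/\sqrt{\ch(W\otimes W^\vee)}$$
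as in \cite{Yos06}. For $\alpha^{-1}$ we use $W^\vee$ in place of $W$, and
on products we use the corresponding pull-backs. These Chern characters are
rational algebraic classes, compatible with duals and tensor products.
Hence the Mukai vector $v=\ch\cdot\sqrt{\td}$ of a kernel defines a map on
cohomology which respects compositions. We denote it by a superscript $H$.

Choose an isomorphism $H^n(X,\OO_X)\cong\C$, and put
$$\theta(t_1,\dots,t_n)=\tr\bigl(\KS(t_1)\circ\dots\circ\KS(t_n)\bigr),
\qquad t_i\in T_yM.$$

\begin{Lem}\label{lem:form}
$\theta$ is a holomorphic $n$-form. Up to a non-zero constant, it is the
component of $\ch_n(P)$ in $H^{n,0}(M)\otimes H^{0,n}(X)$. If $P_y$ is
point-like, then $\theta(y)\ne0$.

Conversely, assume that $\theta(y)\neq0$ and that $\KS$ is bijective at
$y$. If $n=3$, or if $n=4$ and $\chi(P_y,P_y)=0$, then $P_y$ is point-like.
\end{Lem}

For the first claims we may replace $P$ by $P\otimes W$. In Hodge
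cohomology, $\ch_n(P)$ is a non-zero multiple of the trace of the $n$-th
power of the Atiyah class. The component of the Atiyah class along
$\Omega^1_M$ restricts to $\KS$ on $\{y\}\times X$; see \cite{BF03, KM09}.
This identifies $\theta$.

Since $P_y$ is simple, Serre duality shows that
$\tr\colon\Ext^n(P_y,P_y)\to H^n(X,\OO_X)$ is bijective. So
$\theta(y)\neq0$ if and only if the algebra map
$\Lambda^*T_yM\to\Ext^*(P_y,P_y)$ is non-zero in degree $n$, that is, if
and only if it is injective. Under the assumptions of the converse, the
dimensions of the Ext groups are $1,3,3,1$, respectively $1,4,6,4,1$. The
map is then bijective. \qed

\smallskip
In particular, the base of a point-like family is smooth and has trivial
canonical bundle.

\section{Calabi--Yau threefolds}\label{sect:three}

In this section $n=3$ and $H^1(X,\OO_X)=0$. Thus
$H^1(X,\C)=H^5(X,\C)=0$. The variety $M$ may be singular.

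\subsection{The theta divisor}
By Serre duality, $K$ has rank zero. Hence $L=\det K$ is an untwisted line
bundle on $M\times M$, and $\kappa=L|_\Delta$. We may assume that $H$ is
very ample. The numbers
$$\ell_1=L|_{M\times\{z\}}\cdot H^2,\qquad
\ell_2=L|_{\{z\}\times M}\cdot H^2$$
do not depend on $z$.

\begin{Prop}\label{prop:theta}
Assume that some $P_y$ is point-like. Then $\ell_1,\ell_2\ge0$, and
$\ell_1=\ell_2=0$ implies (\ref{orth}).
\end{Prop}

By (\ref{range}), the restriction of $K$ to the complement of $\Delta$ is
locally a map $V^1\to V^2$ between vector bundles of equal rank, placed in
degrees one and two. Its determinant is a section of $L$, which vanishes
exactly where (\ref{orth}) fails. By lemma \ref{lem:local}(2), this section
is not identically zero. Its zero scheme $\Theta$ is therefore an effective
Cartier divisor on $(M\times M)\setminus\Delta$.

For general $z$, the fiber $\Theta_z$ of the second projection is an
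effective Cartier divisor on $M\setminus\{z\}$. Intersecting it with a
general curve cut out by two members of $|H|$, we find $\ell_1\ge0$, with
equality only if $\Theta_z$ is empty. The same holds for $\ell_2$ and the
first projection. Every component of $\Theta$ has dimension five, so it
dominates at least one factor. Hence $\ell_1=\ell_2=0$ forces
$\Theta=\emptyset$. \qed

\subsection{The Hodge--Riemann inequality}

\begin{Prop}\label{prop:HR}
We have $\kappa\cdot H^2\ge\ell_1+\ell_2$.
\end{Prop}

Let $C$ be the normalization of a general curve cut out by two members of
$|H|$. The class $\alpha$ is trivial on $C$, so $P$ pulls back to an
ordinary perfect complex $P_C$ on $C\times X$. Let $w$ be the component of
$\ch(P_C)$ in $H^1(C)\otimes H^*(X)$. The only odd cohomology of $X$ is
$H^3$. Therefore $w$ lies in $H^1(C)\otimes H^3(X)$ and is a K\"unneth
component of $\ch_2(P_C)$. In particular, it is a real class of type
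$(2,2)$, and it does not change when $P_C$ is replaced by its dual.

On $C\times C$, Grothendieck--Riemann--Roch gives
$$\ch(K)=\int_X\ch(P_1^\vee)\,\ch(P_2)\,\td_X .$$
So the component of $c_1(L)$ in $H^1(C)\otimes H^1(C)$ is $\int_Xw_1w_2$,
where $w_1,w_2$ are the two pull-backs of $w$. The other two K\"unneth
components have degrees $\ell_1$ and $\ell_2$. Restricting to the diagonal
of $C\times C$, we obtain
$$\kappa\cdot H^2=\ell_1+\ell_2+\int_{C\times X}w^2 .$$
Since $H^3(C)=0$ and $H^5(X)=0$, the class $w$ is primitive for any product
polarization of the fourfold $C\times X$. The Hodge--Riemann relations give
$\int w^2\ge0$. \qed

\subsection{Proof of theorem \ref{thm:three}}
The two propositions show that $\kappa\cdot H^2\ge0$, and that equality
implies (\ref{orth}). In that case, for every $y$, the complex $Q$ of lemma
\ref{lem:local} has cohomology of finite length. It lies in degrees
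$[-3,0]$ and has $H^0(Q)=\C$. By proposition \ref{prop:intersection}(3),
$M$ is smooth. By proposition \ref{prop:criterion}, $\Phi$ is an
equivalence.

Conversely, if $M$ is smooth and $\Phi$ is an equivalence, then $K$ is
supported on $\Delta$, which has codimension three. Hence $L$ and $\kappa$
are trivial.

Finally, suppose that $M$ is smooth and $\KS$ is everywhere bijective. The
cohomology sheaves of $K|_\Delta$ are then $\OO_M$, $T_M$, $T_M^\vee$,
$\OO_M$ in degrees $0,1,2,3$, so $\kappa\cong\omega_M^{2}$. For a
point-like family this bundle is trivial by lemma \ref{lem:form}. \qed

\smallskip
The last paragraph and lemma \ref{lem:form} also give the following form of
the theorem.

\begin{Cor}
Let $M$ be a smooth projective three-dimensional connected component of a
moduli space of stable objects on $X$. Then $\Phi$ is an equivalence if and
only if $\omega_M$ is numerically trivial and $\theta\neq0$.
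\end{Cor}

\section{The index of a point-like family}\label{sect:index}

We return to arbitrary $n\ge3$. In this section and the next, the family is
point-like.

\subsection{The complement of the diagonal}
Let $\Psi$ be the right adjoint of $\Phi$. Its kernel is $P^\vee[n]$. We
identify functors with their kernels, and natural transformations always
mean morphisms of kernels.

\begin{Prop}\label{prop:N}
We have $\Psi\Phi=\OO_\Delta\oplus N$, where $\Supp N$ is disjoint from
$\Delta$ and is the set where (\ref{orth}) fails. Every irreducible
component of $\Supp N$ has codimension at most $n-2$ in $M\times M$. If
$N\neq0$ and all components have codimension exactly $n-2$, then
$v(N)\ne0$.
\end{Prop}

Let $N$ be the cone of the unit $\OO_\Delta\to\Psi\Phi$. Evaluate the unit
on $\OO_z$ and apply $\RHom(\OO_y,-)$. This identifies the fiber of $N$ at
the corresponding point, up to a fixed shift, with the cone of
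$$\RHom(\OO_y,\OO_z)\to\RHom(P_y,P_z).$$
For $y=z$ the cone vanishes by lemma \ref{lem:local}(2). This determines
the support of $N$, and the triangle splits because the supports are
disjoint.

By (\ref{range}), $N$ is locally a complex of free modules in a fixed
interval of degrees of length $n-2$. Now apply proposition
\ref{prop:intersection} at the generic points of $\Supp N$. Part (1) bounds
the codimension. Under the last assumption, part (2) shows that
$\ch_{n-2}(N)$ is, up to sign, the class of a non-zero effective cycle. It
is the leading term of $v(N)$. \qed

\subsection{The index}

\begin{Thm}\label{thm:index}
There is a positive integer $d$ such that $\Phi^H\Psi^H=d\cdot\id$ on
$H^*(X,\C)$. We have $e(M)=d\,e(X)$, and the counit
$\Phi\Psi\to\id$ has a section.
\end{Thm}

\subsubsection{The functor $B=\Phi\Psi$ commutes with Hochschild
cohomology.}
Since $N$ is supported away from the diagonal, the natural map
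$$\Ext^*(\OO_\Delta,\OO_\Delta)\to\Ext^*(\OO_\Delta,\Psi\Phi)
=\Ext^*(\Phi,\Phi)$$
is bijective. Thus for every $\xi\in\HH^i(X)=\Ext^i(\id,\id)$ there is an
$\eta\in\Ext^i(\OO_\Delta,\OO_\Delta)$ with $\xi\Phi=\Phi\eta$. If
$\epsilon$ denotes the counit, naturality gives
$$\epsilon\circ(\Phi\Psi\xi)=\xi\circ\epsilon
=\epsilon\circ(\xi\Phi\Psi)=\epsilon\circ(\Phi\eta\Psi).$$
By adjunction, $\Psi\xi=\eta\Psi$. It follows that $\xi B=B\xi$ in
$\Ext^i(B,B)$.

\subsubsection{It acts on cohomology by an integer.}
We recall the description of Hochschild homology from \cite{CW10}. If $S$
is the Serre functor of $X$, then $\HH_i(X)=\Hom(S^{-1}[i],\id)$. A kernel
$B$ with right adjoint $B^R$ acts by
\begin{equation}\label{push}
B_*(x)=\epsilon_B\circ(BxB^R)\circ\gamma_B ,
\end{equation}
where $\gamma_B\colon S^{-1}\to BS^{-1}B^R$ comes from the adjunctions and
$\epsilon_B\colon BB^R\to\id$ is the counit. By \cite[Theorem 1.2]{MS09},
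the modified Hochschild--Kostant--Rosenberg isomorphism
$\HH_*(X)\cong H^*(X,\C)$ identifies $B_*$ with $B^H$.

From (\ref{push}) and $\xi B=B\xi$ we get $B_*(\xi\circ x)=\xi\circ B_*(x)$.
Since $S=[n]$, the $\HH^*(X)$-module $\HH_*(X)$ is free of rank one. It is
generated by an isomorphism $x_0\colon S^{-1}[n]\to\id$, which spans
$\HH_n(X)$. As $B_*$ preserves the degree, it is multiplication by a scalar
$d$. Applying $B^H$ to the class of a point $p$, we find
$d=\chi(X,B(\OO_p))\in\Z$.

\subsubsection{Positivity.}
Choose holomorphic volume forms $\Omega_X$ and $\Omega_M$, and put
$\gamma=\ch_n(P)=\ch_n(P^\vee[n])$. The maps $\Phi^H$ and $\Psi^H$ preserve
the difference $p-q$ of the Hodge degrees. On $H^{n,0}$ they are therefore
given by the real correspondences $\gamma_*$ and $\gamma^*$; the Todd
classes do not contribute to these components. By lemma \ref{lem:form},
$\gamma^*\Omega_X=c\,\Omega_M$ with $c\neq0$. Hence
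$$d\int_X\Omega_X\wedge\overline\Omega_X
=\int_X\gamma_*\gamma^*\Omega_X\wedge\overline\Omega_X
=|c|^2\int_M\Omega_M\wedge\overline\Omega_M ,$$
and $d>0$.

\subsubsection{The remaining claims.}\label{subsub:a}
Put $a=\Psi^H\Phi^H=\id+N^H$. Then
\begin{equation}\label{quadratic}
a^2=d\,a .
\end{equation}
The supertrace of $a$ equals that of $\Phi^H\Psi^H$, which is $d\,e(X)$. By
the Lefschetz formula, the supertrace of $N^H$ is $\int_\Delta v(N)=0$.
Thus $e(M)=d\,e(X)$.

By (\ref{push}), the isomorphism $d\,x_0=B_*(x_0)$ factors through
$\epsilon_B$. The counit $\epsilon_B$ of the composite adjunction in turn
factors through $\epsilon\colon\Phi\Psi\to\id$. So $\epsilon$ has a
section. \qed

\subsection{Proof of theorem \ref{thm:general}(1)}
It remains to quote \cite[Lemma 2.10]{Bal15}. If the counit of an
adjunction $\Phi\dashv\Psi$ between idempotent-complete additive categories
has a natural section, then the monad $\Psi\Phi$ is separable, and $\Psi$
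identifies the target of $\Phi$ with the category of modules over this
monad. \qed

\section{Subvarieties disjoint from the diagonal}\label{sect:diagonal}

\subsection{Three restrictions}

\begin{Prop}\label{prop:avoid}
Let $M$ be a smooth connected projective variety of dimension $n\ge3$ with
trivial canonical bundle. Let $\Gamma\subset M\times M$ be an irreducible
closed subvariety of codimension $c\le n-2$.
\begin{enumerate}
\item If $b_i(M)=b_i(\P^n)$ for $i\le c$, then $\Gamma$ meets $\Delta$.
\item If $h^{p,0}(M)=0$ for $0<p<n$ and $\Gamma$ dominates one of the
factors, then $\Gamma$ meets $\Delta$.
\item If $M$ is an irreducible holomorphic symplectic fourfold, then
$\Gamma$ meets $\Delta$.
\end{enumerate}
\end{Prop}

\subsubsection{Small Betti numbers.}
Let $h$ be an ample class. Write $[\Gamma]=\sum_j\gamma_j$ with
$\gamma_j\in H^j(M)\otimes H^{2c-j}(M)$. One of the two degrees is at most
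$c$. So $\gamma_j=0$ for odd $j$, and $\gamma_{2i}$ has the form
$h^i\otimes u$ or $u\otimes h^{c-i}$. Evaluating each term gives
$$\Bigl(\int_Mh^n\Bigr)\int_M[\Gamma]|_\Delta\cdot h^{n-c}
=\sum_{i=0}^c\int_\Gamma h^{n-i}\otimes h^{n-c+i}.$$
The summands are non-negative. They are not all zero, because
$h\otimes1+1\otimes h$ is ample. This proves (1).

\subsubsection{A holomorphic form attached to the diagonal.}
The line bundle $p_2^*\omega_M\cong\OO$ is a direct summand of
$\Omega^n_{M\times M}$. Project the class
$[\Delta]\in H^n(M\times M,\Omega^n)$ to this summand, and call the result
$\overline\delta\in H^n(M\times M,\OO)$. Since $[\Delta]$ acts as the
identity, $\overline\delta$ is the tensor in
$H^*(M,\OO_M)^{\otimes2}$ dual to the Serre pairing.

The class $[\Delta]$ comes from local cohomology along $\Delta$. So if
$\Gamma\cap\Delta=\emptyset$, then $\overline\delta$ pulls back to zero on
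a resolution of $\Gamma$. By Hodge symmetry, \emph{the conjugate
holomorphic $n$-form $\delta$ vanishes on the smooth locus of $\Gamma$.} We
will derive a contradiction from this in cases (2) and (3).

\subsubsection{The Calabi--Yau case.}
Here $\delta=c_1\,p_1^*\Omega_M+c_2\,p_2^*\Omega_M$ with $c_1c_2\neq0$.
Suppose that $\Gamma$ dominates the first factor, and let $T$ be its
tangent space at a general point. Then $p_1^*\Omega_M$ is non-zero on $T$.
Hence so is $p_2^*\Omega_M$, and both $dp_1$ and $dp_2$ are surjective on
$T$.

The vectors of $T$ whose contraction with $p_i^*\Omega_M$ is zero form the
subspace $\ker dp_i$. The two forms are proportional, so these two kernels
coincide. Their intersection is zero. Thus $\dim\Gamma=n$, contrary to
$c\le n-2$.

\subsubsection{The symplectic case.}
By (1), we may assume $c=2$. Let $\sigma_1,\sigma_2$ be the two pull-backs
of the symplectic form. Up to a constant,
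$$\delta=\sigma_1^2+\sigma_1\sigma_2+\sigma_2^2 .$$
At a smooth point of $\Gamma$, let $\nu$ be the exterior product of a basis
of the conormal space. The vanishing of $\delta$ on $\Gamma$ means
$\delta\wedge\nu=0$. Decompose $\nu=\nu_{20}+\nu_{11}+\nu_{02}$ according
to the two factors of $M\times M$. The components of $\delta\wedge\nu$ give
$$\sigma_1\sigma_2\nu_{11}=0,\qquad
\sigma_1^2\nu_{02}+\sigma_1\nu_{20}\sigma_2=0,\qquad
\nu_{20}\sigma_2^2+\sigma_1\sigma_2\nu_{02}=0 .$$
On a four-dimensional symplectic space, multiplication by the symplectic
form is injective on one-forms. So $\nu_{11}=0$. The second equation shows
that $\nu_{02}$ is a multiple of $\sigma_2$, and the third that $\nu_{20}$
is a multiple of $\sigma_1$. A non-zero combination of $\sigma_1$ and
$\sigma_2$ has rank at least four, whereas $\nu$ has rank two. \qed

\subsection{Proof of theorem \ref{thm:general}(2)}
By propositions \ref{prop:N} and \ref{prop:avoid}(2), no component of
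$\Supp N$ dominates a factor. This gives the claim about (\ref{orth}).

The class $v(N)$ is a rational combination of classes of subvarieties of
$\Supp N$, and the pull-back of $\Omega_M$ from either factor vanishes on
each of them. Thus $N^H(\Omega_M)=0$, that is, $a(\Omega_M)=\Omega_M$.
Equation (\ref{quadratic}) now gives $d=1$. \qed

\subsection{Proof of theorem \ref{thm:general}(3)}
By proposition \ref{prop:criterion}, we have to show that $N=0$. In case
(a) this follows from propositions \ref{prop:N} and \ref{prop:avoid}(1).

In case (b), Serre duality gives $h^{3,0}(M)=h^{1,0}(M)=0$, so
$\chi(\OO_M)=2+h^{2,0}(M)$ is positive. By the Beauville--Bogomolov
decomposition \cite{Bea83}, a finite \'etale covering of $M$ is a simply
connected Calabi--Yau fourfold, an irreducible symplectic fourfold, or a
product of two K3 surfaces. Their holomorphic Euler characteristics are
$2$, $3$ and $4$. If $h^{2,0}(M)>0$, the covering is therefore trivial.
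Then $M$ is irreducible symplectic by our assumption, and proposition
\ref{prop:avoid}(3) applies.

It remains to treat $h^{2,0}(M)=0$. Suppose that $N\ne0$. By proposition
\ref{prop:avoid}(1), every component of $\Supp N$ has codimension exactly
two, so $v(N)\neq0$ by proposition \ref{prop:N}. By proposition
\ref{prop:avoid}(2), such a component dominates neither factor. Having
dimension six, it is a product $D\times D'$ of two prime divisors. These
are disjoint, because $D\times D'$ avoids $\Delta$.

By the K\"unneth formula for the homology of $D\times D'$, we can write
$$v(N)=\sum_ku_k\otimes w_k ,$$
where $u_k$ and $w_k$ are homogeneous classes supported on two disjoint
divisors. Up to sign, the trace of the operator defined by
$u_k\otimes w_k$ is $\int_Mu_kw_k=0$. So the \emph{ordinary} trace of $N^H$
vanishes, and $\tr(a)=\dim H^*(M,\C)$.

By part (2) of the theorem and (\ref{quadratic}), $a$ is a projector. Hence
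$a=\id$ and $v(N)=0$, a contradiction. \qed

\subsection{Proof of corollary \ref{cor:four}}
We have $e(M)=d\,e(X)\ne0$. A non-zero holomorphic one-form on $M$ is
parallel for a Ricci-flat metric, so it would have no zeros and force
$e(M)=0$. Thus $b_1(M)=0$. A product of two K3 surfaces has Euler
characteristic $576$, which is excluded by the assumption on $e(X)$. \qed

\section{Moduli spaces which are not partners}\label{sect:examples}

\subsection{A construction}
Let $S$ be a K3 or abelian surface with a fibration in integral curves of
arithmetic genus one, with fiber class $f$. For $s\in S$, let $F_s$ be the
ideal sheaf of $s$ in the fiber through $s$. These sheaves exhibit $S$ as a
fine two-dimensional moduli space of stable sheaves on itself. They define
an autoequivalence of $D(S)$ by \cite{Muk87, Bri99}.

Let a non-trivial finite group $G$ act on $S$ so that $g^*f\neq f$ for all
$g\neq1$, and let it act freely on a smooth connected projective variety
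$Y$. Assume that $X=(S\times Y)/G$ has trivial canonical bundle. Write
$\pi$ for the quotient map.

\begin{Prop}
The sheaves $P_{(s,y)}=\pi_*(F_s\boxtimes\OO_y)$ are stable and point-like.
They identify $M=S\times Y$ with a connected component of the moduli space
of stable sheaves on $X$. Its index is $|G|$.
\end{Prop}

The map $\pi$ embeds $S\times\{y\}$. So $P_{(s,y)}$ is torsion-free of rank
one on an integral curve, and hence stable for every polarization.

The functor $\Phi$ is the composition of an autoequivalence with $\pi_*$.
For $E=F_s\boxtimes\OO_y$ we have
$$\Ext^*(\pi_*E,\pi_*E)=\bigoplus_{g\in G}\Ext^*(g^*E,E)=\Ext^*(E,E),$$
since the translates of $E$ have disjoint supports. Thus $\pi_*E$ is
point-like and $\KS$ is bijective.

If $\pi_*E\cong\pi_*E'$ for two members of the family, then $E'\cong g^*E$
for some $g$. Comparing fiber classes gives $g=1$. Hence the map from $M$
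to the moduli space is injective, \'etale and proper. Finally,
$\Phi\Psi=\pi_*\pi^*$ acts on cohomology by $|G|$. \qed

\subsection{A threefold}
Let $S$ be the square of an elliptic curve, fibered by a projection. Let
$G=\Z/3$ act by $(s_1,s_2)\mapsto(s_2,-s_1-s_2)$. This matrix has
determinant one and no rational eigenvector. Let $Y$ be an elliptic curve
on which $G$ acts by translations.

Then $M$ is an abelian threefold, with total Betti number $64$, while $X$
has total Betti number $24$ and $b_1(X)=2$. So $M$ is not a twisted partner
of $X$, and the assumption $H^1(X,\OO_X)=0$ in theorem \ref{thm:three}
cannot be dropped. Taking an abelian surface for $Y$ shows in the same way
that $b_1(M)=0$ is needed in theorem \ref{thm:general}(3b).

\subsection{A fourfold}
Let $S\subset(\P^1)^3$ be a very general surface of degree $(2,2,2)$. Its
Picard group is generated by the three fiber classes $f_i$, with
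$f_i\cdot f_j=2$ for $i\neq j$. There are no classes of square $-2$, so all
fibers are integral. The covering involution of the projection to the first
two factors is anti-symplectic, and sends $f=f_3$ to $2f_1+2f_2-f_3$. Let
$Y$ be a K3 surface with an Enriques involution, and let $G=\Z/2$.

Then $X$ has trivial canonical bundle and $h^{p,0}(X)=0$ for $0<p<4$. The
moduli space $M$ is a product of two K3 surfaces. Since $e(M)=576$ and
$e(X)=288$, it is not a twisted partner of $X$.

\subsection{Comments}
In these examples $d>1$, and $\Supp N$ dominates both factors. We know no
example with $d=1$ and $N\neq0$. The argument for fourfolds does not extend
to $n\ge5$, for two reasons. A component of $\Supp N$ which dominates
neither factor need not be a product. Also, along a component of
codimension less than $n-2$, the contributions of different cohomology
sheaves to $v(N)$ may cancel.

\end{document}
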